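# Well-posedness of the time-harmonic Maxwell equations with Sobolev coefficients, and its failure in birefringent media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the Lipschitz hypothesis in the uniqueness theory of the anisotropic Maxwell equations in $\mathbb R^3$ can be replaced by $W^{1,p}$ regularity. The answer depends on birefringence. If the tensors $\epsilon$ and $\mu$ are pointwise proportional and piecewise $W^{1,p}$ for some $p>3$, then the scattering problem is well posed at every frequency, with no monotonicity assumption. Without proportionality this fails for every finite $p$: we construct a permittivity belonging to all these spaces for which, with $\mu$ constant, the homogeneous equations have a compactly supported solution. The positive result follows from a new unique continuation theorem. This theorem also gives weak unique continuation for $\nabla\cdot(A\nabla v)=0$ in three dimensions for every positive-definite matrix $A\in W^{1,p}$, $p>3$.

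## 1 Introduction

### 1.1 The Maxwell problem

Given $\omega>0$ and compactly supported $J,K\in L^2(\mathbb R^3)$, we seek $E,H\in H_{\rm loc}(\operatorname{curl};\mathbb R^3)$ such that
$$
i\omega\epsilon E+\nabla\times H=J,\qquad -i\omega\mu H+\nabla\times E=K,\tag{1.1}
$$
$$
\big|\sqrt{\epsilon_0}\,E-\sqrt{\mu_0}\,H\times x/|x|\big|=O(|x|^{-2})\quad\text{as }|x|\to\infty.\tag{1.2}
$$
The matrices $\epsilon,\mu$ are real, symmetric, bounded and uniformly positive definite. Outside a ball they equal $\epsilon_0I$ and $\mu_0I$.

For such coefficients, uniqueness implies existence [19, Theorem 2.10]. By Rellich's lemma, a solution with $J=K=0$ has compact support. Well-posedness is therefore equivalent to the absence of compactly supported solutions.

### 1.2 Statement of the main results

**Notation.** $\mathsf{SPD}$ is the set of real symmetric positive-definite $3\times3$ matrices. Functions in $W^{1,p}$, $p>3$, are identified with their continuous representatives. Dot products of complex vectors are bilinear.

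**Theorem 1.1 (Well-posedness without birefringence).** *Let $\Omega_1,\dots,\Omega_N$ be disjoint connected Lipschitz open sets whose closures cover $\mathbb R^3$, and let $p>3$. Suppose that $\epsilon$ and $\mu$ agree on each $\Omega_j$ with functions in $W^{1,p}_{\rm loc}(\mathbb R^3)$, and that $\mu(x)$ is a scalar multiple of $\epsilon(x)$ for almost every $x$. Then (1.1)–(1.2) has exactly one solution, for every $\omega>0$.*

**Theorem 1.2 (Ill-posedness with birefringence).** *Let $\omega>0$ and $\mu=\mu_0I$. There is a permittivity $\epsilon$ as in §1.1, smooth away from the unit sphere, with*
$$
\epsilon-\epsilon_0I\in W^{1,p}(\mathbb R^3)\quad\text{for every }p<\infty,
$$
*such that (1.1) with $J=K=0$ has a non-zero $C^1$ solution supported in the closed unit ball.*

Theorem 1.1 is a consequence of the following local result.

**Theorem 1.3 (Unique continuation with $W^{1,p}$ leading coefficients).** *Let $\Omega\subset\mathbb R^3$ be open and connected, $p>3$, $A\in W^{1,p}_{\rm loc}(\Omega;\mathsf{SPD})$ and $V\in L^p_{\rm loc}(\Omega)$. Let $u$ be a finite family of vector fields in $L^2_{\rm loc}(\Omega;\mathbb C^3)$ such that $\nabla\times u$ and $\nabla\cdot(Au)$ are locally integrable and*
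$$
|\nabla\times u|+|\nabla\cdot(Au)|\le V|u|.
$$
*If $u$ vanishes on a non-empty open set, then $u=0$.*

**Corollary 1.4 (Scalar equations).** *Let $\Omega,p,A$ be as in Theorem 1.3, $b\in L^p_{\rm loc}$ and $q\in L^{p/2}_{\rm loc}$. An $H^1_{\rm loc}$ solution of $\nabla\cdot(A\nabla v)+b\cdot\nabla v+qv=0$ that vanishes on a non-empty open set is zero.*

### 1.3 Examples of coefficients covered by Theorem 1.1

**Example 1.5 (Deformed isotropic media).** Take a piecewise-$W^{1,p}$ isotropic medium. Push it forward by a $C^1$ diffeomorphism of class $W^{2,p}$ that is the identity outside a ball. The resulting anisotropic tensors are proportional.

**Example 1.6 (Dense singularities).** Let $(x_j)$ be dense in a ball, $\chi\ge0$ a smooth cut-off, $(M_j)$ a bounded sequence in $\mathsf{SPD}$, and $0<\gamma<1$. Set
$$
\epsilon/\epsilon_0=\mu/\mu_0=I+\chi\sum_j2^{-j}|x-x_j|^\gamma M_j.
$$
Theorem 1.1 applies, however small $\gamma$ is, with $3<p<3/(1-\gamma)$.

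### 1.4 Discussion of the results and their novelty

#### 1.4.1 Earlier work on well-posedness

Nguyen and Wang [18] proved unique continuation for Lipschitz anisotropic $\epsilon,\mu$. Ball, Capdeboscq and Tsering-Xiao [4] deduced uniqueness for piecewise-Lipschitz media, and we use their argument to cross interfaces.

Chaumont-Frelet, Moiola and Spence [7], whose paper is our starting point, obtained well-posedness and explicit bounds for $L^\infty$ coefficients that are radially monotone. Their result does not apply to general media, in particular to those that trap rays.

The class $W^{1,p}$, $p>3$, is the one used in the regularity theory of Alberti and Capdeboscq [1]. Theorems 1.1 and 1.2 decide whether it also suffices for uniqueness. A compactly supported Maxwell field with Hölder coefficients was constructed by Demchenko [8]. Theorem 1.2 gives one with a full derivative in every $L^p$, and with $\mu$ constant.

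#### 1.4.2 Earlier work on unique continuation

The classical hypothesis on the leading matrix is Lipschitz continuity [3]. Under that hypothesis, Wolff [21] and Koch and Tataru [13] treated lower-order terms of critical integrability. Hölder continuity does not suffice [20, 17, 16, 9].

Jeznach [12] recently reached Osgood moduli of continuity such as the log-Lipschitz one, and Liu [15] treated *scalar* $C^{1/2}$ conductivities. Neither class contains the $W^{1,p}$ matrices for any finite $p$. We know of no published result covering these matrices.

#### 1.4.3 The exponent $p$

The value $p=3$ is the scale-invariant one. Corollary 1.4 fails for $p<3$, even with $A=I$, by the examples in [14]. We do not settle $p=3$, nor whether less could be assumed of $A$ alone. Unlike [7], we do not estimate how the solution operator depends on $\omega$.

#### 1.4.4 Overview of the proofs

If Theorem 1.3 failed, an exponentially weighted solution would concentrate on a thin cylinder, which we call a plate. We show that it then concentrates on a smaller plate on which $\nabla A$ is still under control. Iterating, we reach a scale at which a constant-coefficient estimate forbids concentration.

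Two ingredients drive the iteration. First, we tilt the weight to move the mass to a favourable place. This is Wolff's idea [21], which we implement with an Alexandrov-type barrier built from Brenier's transport map [6]. Second, we make the weight harmonic along the plate, so that essentially only the variation of $A$ *across* the plate matters. This exploits isothermal coordinates, as in the planar theory [5].

A birefringent medium induces two conformal structures on a plate, and no weight need be harmonic for both. Theorem 1.2 turns this obstruction into a counterexample. Its proof uses Hörmander's complex-phase wave packets [11, Chapter 26], and the scheme of gluing approximate solutions and absorbing the error into a coefficient, as in [20, 2].

## 2 Concentration on plates

### 2.1 Plates, weights and configurations

In §§2–3 we fix $3<p<\infty$ and assume
$$
|\nabla A|\le W,\qquad |\nabla\times u|+|\nabla\cdot(Au)|\le(W+V_0)|u|,\tag{2.1}
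$$
where $W\in L^p$ and $V_0$ is a constant. The constants $c,C$, and those implicit in $\lesssim$ and $\asymp$, depend only on $p$. We write $\langle f\rangle_P=(|P|^{-1}\int_P|f|^p)^{1/p}$.

We use the standard interior and Dirichlet $W^{1,p}$ estimates on balls for divergence-form operators whose matrix is uniformly close to $I$. When the gradient of the matrix is also small in $L^p$, we use the $W^{2,p}$ estimates. Both follow by perturbation from the Calderón–Zygmund estimates; see [10].

A *plate* is a set $P=\{|x'|<\ell,\ |x_3|<w\}$, in some orthonormal coordinates $x=(x',x_3)$, with $\theta:=w/\ell\le1$. Its normal is $n=e_3$, and $sP$ denotes the concentric dilate. Set
$$
a_n=\Big(\frac{An\cdot n}{\det A}\Big)^{1/2}\Big(A-\frac{An\otimes An}{An\cdot n}\Big),\qquad \Delta_nf=\nabla\cdot(a_n\nabla f).
$$
Then $a_nn=0$, and $a_n$ has determinant one on $n^\perp$. Let $\bar a(x')$ be the mean of $a_n$ over $|x_3|<w$. A weight $\psi$ is *adapted* to $P$ if
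$$
\psi=h(x')+\zeta_3x_3,\qquad \nabla'\cdot(\bar a\nabla'h)=0,
$$
where $h\in H^1$ is real and $\zeta_3\in\mathbb R$.

**Definition 2.1 (Configuration).** A *configuration of type $(\delta,\eta)$* consists of a plate $P$, an adapted weight $\psi$, and numbers $t\ge1$ and $k$, with the following properties.

- **(C1)** $u\not\equiv0$ on $P$, and $\int_{P\setminus\frac18P}e^{2\psi}|u|^2\le e^{-t}\int_Pe^{2\psi}|u|^2$.
- **(C2)** $|h-\zeta'\cdot x'-{\rm const}|\le\delta t/\theta$ for some $\zeta'\in\mathbb R^2$, and $k\ge\max\{|\zeta|,t/w\}$, where $\zeta=(\zeta',\zeta_3)$.
- **(C3)** $k\ell w\langle W\rangle_P\le\eta\theta^{1/3}t$, $\ |A-I|\le\eta$ on $P$, and $V_0\ell\le\eta$.

We always take $\delta\le1$ and $\eta$ small.

### 2.2 Two lemmas about weights

**Lemma 2.2 (Correcting an adapted weight).** *Consider a configuration of type $(\delta,\eta)$ and put $B=\delta t/(\ell w)$. There is $\varrho\ge kW$ with $\langle\varrho\rangle_P\lesssim k\langle W\rangle_P$ such that the following hold.*

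*(i) On $\frac34P$, $\ |\nabla'h-\zeta'|\lesssim(\delta+\eta)t/w$ and $|\nabla'^2h|\lesssim B+\varrho$.*

*(ii) There is $\tilde\psi$ with $|\tilde\psi-\psi|\lesssim\eta t$ on $P$ such that, on $\frac12P$, $|\nabla\tilde\psi|\lesssim k$ and*
$$
|\nabla'^2\tilde\psi|\lesssim B+\varrho,\quad|\nabla'\partial_3\tilde\psi|\le\varrho,\quad|\partial_3^2\tilde\psi|\le\varrho/\theta,\quad|\Delta_n\tilde\psi|\le\theta\varrho .
$$

*Proof.* Use the variables $y=(x'/\ell,x_3/w)$, and put $a=a_n$ and $\beta=\ell\langle W\rangle_P\le\eta$. By the Poincaré and Morrey inequalities,
$$
\|\nabla a\|_p+\|a-a(0)\|_\infty\lesssim\beta,\qquad\|\partial_3a\|_p+\|a-\bar a\|_p\lesssim\theta\beta .
$$
Let $h_1$ be $h$ minus the affine function in (C2), and let $b=\delta t/\theta\le k\ell$. Interior estimates on the disc of radius $7/8$ give $\|h_1\|_{W^{2,p}}\lesssim b+\beta k\ell$. This proves the gradient bound in (i).

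It also gives $\|a(0):\nabla^2h_1\|_p\lesssim\beta k\ell$. Hence $h_1$ is a solution of the homogeneous constant-coefficient equation plus a function with $W^{2,p}$ norm $O(\beta k\ell)$. On the disc of radius $3/4$, the Hessian of the first part is $O(b+\beta k\ell)$ pointwise. This proves (i).

Let $\mathcal L=\nabla'\cdot a\nabla'+\partial_3^2$. On the ball $|y|<3/4$ solve
$$
\mathcal L\chi=-\nabla'\cdot\big((a-\bar a)\nabla'h\big)
$$
with zero boundary values, and extend $\chi$ by zero. Then $\|\chi\|_{W^{1,p}}\lesssim\theta\beta k\ell\le\eta t$, and $\|\chi\|_{W^{2,p}}\lesssim\beta k\ell$ on the ball. Differentiating $\mathcal L(h+\chi)=0$ gives
$$
\mathcal L\partial_3\chi=-\nabla'\cdot\big(\partial_3a\,\nabla'(h+\chi)\big).
$$
Thus $\|\nabla\partial_3\chi\|_p\lesssim\theta\beta k\ell$ on the half-size cylinder, which is compactly contained in the ball. Finally $\nabla'\cdot(a\nabla'(h+\chi))=-\partial_3^2\chi$. Taking $\tilde\psi=\psi+\chi$ and undoing the scaling proves (ii). ∎

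**Lemma 2.3 (Returning to an adapted weight).** *Let $A$ be close to $I$ on a plate $P$, let $f\in W^{2,p}(P)$ be real, and put*
$$
\mathsf e=\big\langle\ell w|\nabla'\partial_3f|+w^2|\partial_3^2f|+\ell^2|\Delta_nf|\big\rangle_P .
$$
*Let $\zeta$ be the mean of $\nabla f$. There is an adapted weight $\psi=h+\zeta_3x_3$ such that*
$$
|f-\psi|\lesssim\mathsf e,\qquad|h-\zeta'\cdot x'-{\rm const}|\lesssim\mathsf e+\ell^2\langle\nabla'^2f\rangle_P .
$$

*Proof.* Rescale as before, and let a bar denote the mean in $y_3$. By Morrey's inequality, $\partial_3f$ is within $C\mathsf e$ of its mean. Hence $|f-\bar f-\zeta_3wy_3|\lesssim\mathsf e$. Also $\|\nabla'(f-\bar f)\|_p\lesssim\mathsf e$. Therefore
$$
\nabla'\cdot(\bar a\nabla'\bar f)=\overline{\nabla'\cdot(a\nabla'f)}-\nabla'\cdot\overline{a\nabla'(f-\bar f)}
$$
is $O(\mathsf e)$ in $W^{-1,p}$ of the disc. The $\bar a$-harmonic function $h$ with the boundary values of $\bar f$ then satisfies $|h-\bar f|\lesssim\mathsf e$. The last assertion follows from Morrey's inequality applied to $\nabla f$. ∎

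### 2.3 Two lemmas about measures

Let $Z$ be the plate with $\ell=w=1$, and let $\mathbb B$ be the unit ball.

**Lemma 2.4 (Choosing a tilt).** *Let $R\ge C$, $T_0\ge1$ and $t\ge CRT_0$. Let $m,\nu$ be probability measures on $Z$, with $\nu$ absolutely continuous and $m(Z\setminus\frac18Z)\le e^{-t}$. There exist $T\in[T_0,t]$, a vector $\lambda$ with $|\lambda|\le t$, and an ellipsoid $\mathcal E\subset\frac12Z$ with centre $y_0$, such that the following hold with $s=T/t$ and $d=s^{3/2}/|\mathcal E|$.*

*(a) $cs\mathbb B\subset\mathcal E-y_0\subset C\sqrt s\,\mathbb B$, and $d\asymp\min\{R,T/T_0\}$.*

*(b) $\nu(\mathcal E)\lesssim d^2|\mathcal E|$.*

*(c) Let $m_\lambda$ be the probability measure proportional to $e^{\lambda\cdot y}m$. If $L$ is linear and $|L|\le1$ on $\mathcal E-y_0$, then*
$$
m_\lambda\{|L(y-y_0)|>\sigma\}\le2e^{-c\sigma^2T}\qquad(0<\sigma\le1).
$$

*Proof.* **Step 1: a barrier.** Put $b=1/100$. By Brenier's theorem [6], there is a convex $b$-Lipschitz function $U_0$ on $\mathbb R^3$, with $U_0(0)=0$, whose gradient sends $\nu$ to the uniform probability measure on $b\mathbb B$. Let $U=U_0+b|y|^2/2$. The map $\xi+by\mapsto\xi$, for $\xi\in\partial U_0(y)$, is $1$-Lipschitz by monotonicity. Hence
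$$
\nu(\mathcal E)\lesssim|\partial U(\mathcal E)|\quad\text{for every ellipsoid }\mathcal E.\tag{2.2}
$$

Let $\Lambda(\xi)=t^{-1}\log\int e^{t\xi\cdot y}\,dm$, and denote Legendre transforms by a star. Set
$$
m_0=\max(\Lambda-U^*),\qquad G=m_0+\Lambda^*-U .
$$
Then $G\ge0$, and $G$ vanishes at $\nabla\Lambda(\xi)$ when $\xi$ is a maximiser.

We have $\Lambda^*=\infty$ outside $\overline Z$. The hypothesis on $m$ gives $\Lambda^*(y)\ge|y|_Z-\frac18-\frac1t$, where $|\cdot|_Z$ is the norm with unit ball $Z$. Also $U\le3b$ on $Z$, and $m_0\ge U(\nabla\Lambda(0))\ge-2b$. Hence $\{G\le b\}\subset\frac14Z$.

**Step 2: a scale.** For $s\le b$ define
$$
S(y,s)=\{\xi:U^*(\xi)+U(y)-\xi\cdot y\le s\},\qquad v(s)=\sup_{G(y)\le s}|S(y,s)| .
$$
For $y\in\frac14Z$, the convex set $S(y,s)$ lies in $3b\mathbb B$. By strong convexity of $U$, it contains a ball of radius $\sqrt{2bs}$. So $v$ is non-decreasing and $c_0s^{3/2}\le v(s)\le C$.

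Compare $v$ with $g(s)=c_0s^{3/2}\min\{R,st/T_0\}$ along the sequence $15^jT_0/t$. At $j=0$ we have $v\ge g$. At the term lying in $(b/15,b]$ we have $v<g$. Thus some term $s\le b/15$ satisfies
$$
g(s)\le v(s)\le v(15s)<g(15s)\lesssim g(s).
$$
Choose $y_1$ with $G(y_1)\le s$ and $|S(y_1,s)|\ge v(s)/2$. Let $\xi_1+D$ be the John ellipsoid of this set, with $D$ centred at zero. Then $|D|\asymp g(s)$ and $c\sqrt s\,\mathbb B\subset D\subset\mathbb B$.

**Step 3: a slope.** For $\xi\in\xi_1+D$,
$$
\xi\cdot y_1-\Lambda^*(y_1)\le\Lambda(\xi)\le m_0+U^*(\xi)\le\xi\cdot y_1-\Lambda^*(y_1)+2s.\tag{2.3}
$$
Let $\xi_0$ maximise $\Lambda(\xi)-\xi\cdot y_1-8s|\xi-\xi_1|_D^2$ on $\xi_1+D$, and let $y_0=\nabla\Lambda(\xi_0)$. By (2.3), $|\xi_0-\xi_1|_D\le\frac12$. Consequently $|(y_0-y_1)\cdot e|\le8s|e|_D$ for all $e$, and
$$
\Lambda(\xi_0+e)-\Lambda(\xi_0)-e\cdot y_0\le8s|e|_D^2\qquad(|e|_D\le\tfrac12).\tag{2.4}
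$$
Take $T=st$, $\lambda=t\xi_0$ and $\mathcal E=y_0+c_*sD^\circ$, where $D^\circ$ is the polar of $D$ and $c_*$ is small. Then (a) holds, and (c) follows from (2.4) by Chernoff's inequality.

**Step 4: the measure of $\mathcal E$.** Let $F(\xi)=U^*(\xi)+U(y_0)-\xi\cdot y_0\ge0$. By (2.3),
$$
G(y_0)+F(\xi_0)=m_0+U^*(\xi_0)-\Lambda(\xi_0)\le2s .
$$
In particular $y_0\in\frac14Z$, so $\mathcal E\subset\frac12Z$. For $\xi\in\xi_1+D$,
$$
F(\xi)\le F(\xi_0)+s+(\xi-\xi_0)\cdot(y_1-y_0)\le15s .
$$
Thus $S_0=S(y_0,15s)$ contains $\xi_1+D$, and $|S_0|\le v(15s)\lesssim|D|$. Convexity gives $S_0\subset\xi_1+CD$.

Let $\xi_2$ be a zero of $F$, and let $\xi\in\partial U(y)$ with $y\in\mathcal E$. Then $F(\xi)\le(\xi-\xi_2)\cdot(y-y_0)$. By convexity the same inequality holds at every point of the segment $[\xi_2,\xi]$. At a point of $\partial S_0$ it would give $15s\le2Cc_*s$, which is false for small $c_*$. Hence $\partial U(\mathcal E)\subset S_0$, and (2.2) gives $\nu(\mathcal E)\lesssim|D|\asymp d^2|\mathcal E|$. ∎

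**Lemma 2.5 (From an ellipsoid to a plate).** *Suppose a probability measure $m$ satisfies (c) for the ellipsoid $\mathcal E=\{\sum x_j^2/L_j^2\le1\}$, with $L_1\ge L_2\ge L_3$. There is $c_1\in(0,1)$ with the following property. Let $0<\sigma\le1$ and*
$$
\ell=L_2/4,\qquad w=\sigma L_3/4,\qquad t=c_1\sigma^2T\ge C .
$$
*Then there is a plate $P\subset\mathcal E$ with these dimensions, normal $e_3$ and centre $(z,0,0)$, such that*
$$
\int_{P\setminus\frac18P}e^q\,dm<e^{-2t}\int_Pe^q\,dm,\qquad q=\gamma\big(x_2^2-(x_1-z)^2\big),\quad\gamma=2000\,t/\ell^2 .
$$

*Proof.* The plate lies in $\mathcal E$ whenever $|z|\le L_1/2$. Integrate both integrals over these $z$. The set $\{|x_1|<L_1/4,\ |x_2|\le\ell/32,\ |x_3|\le w/32\}$ has measure at least $\frac12$. So the integral over $P$ contributes at least $c\gamma^{-1/2}$.

In $P\setminus\frac18P$, points with $|x_2|>\ell/32$ or $|x_3|>w/32$ contribute at most $C\gamma^{-1/2}\exp(\gamma\ell^2-c\sigma^2T)$. The other points have $|x_1-z|\ge\ell/16$ and contribute at most $C\gamma^{-1/2}\exp(\gamma\ell^2/1024-\gamma\ell^2/256)$. For small $c_1$, both bounds are $O(\gamma^{-1/2}e^{-5t})$. Some $z$ therefore has the required property. ∎

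### 2.4 A constant-coefficient estimate

Given a plate and $\zeta\in\mathbb R^3$, put $\kappa=|\zeta|+1/w$ and
$$
D_0=1/w,\quad D_j=\partial_j-\zeta_j\ \ (j=1,2,3),\qquad\ell_1=\ell_2=\ell,\quad\ell_0=\ell_3=w .
$$

**Lemma 2.6 (The conjugated Laplacian on a plate).** *Suppose that $(D_1^2+D_2^2+D_3^2)v$ is a finite sum of terms $D_jf$ and $D_iD_jf$, $0\le i,j\le3$, where $v$ and every $f$ are supported in $P$. Then $\|v\|_2$ is at most $C$ times the sum of the sizes of these terms, where*

- *the size of $D_jf$ is the smaller of $\ell_j\|f\|_2$ and $(\kappa\ell)^{2/3}\|f\|_{6/5}$;*
- *the size of $D_iD_jf$ is the smallest of*
$$
\kappa\ell_j\|f\|_2,\qquad(\kappa w)^2\|f\|_2,\qquad\kappa w\|f\|_2+\kappa\ell^{1/3}\|f\|_{L^{6/5}_{x'}L^2_{x_3}} .
$$

*If $|\zeta'|\le\kappa/2$, every $\ell_j$ in these sizes may be replaced by $w$.*

*Proof.* For a polynomial $Q$ of degree at most two, let
$$
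\tilde Q=\sum_\gamma|\partial^\gamma Q|\,\ell_1^{-\gamma_1}\ell_2^{-\gamma_2}\ell_3^{-\gamma_3}.
$$
Put $Y=i\xi-\zeta$ and $\Pi=Y\cdot Y$, so that $\tilde\Pi\asymp|\Pi|+\sum_{j=1}^3|Y_j|/\ell_j+w^{-2}$.

Malgrange's inequality (see [11, Lemma 7.3.12], rescaled) bounds $\tilde\Pi(\xi)|\hat v(\xi)|$ by a constant times the mean of $|\Pi\hat v|(\xi+z)$ over the complex polydisc $|z_j|<1/\ell_j$. There $|Q(\xi+z)|\lesssim\tilde Q(\xi)$, and $|e^{-iz\cdot x}|\lesssim1$ on $P$. It therefore suffices to bound the Fourier multiplier $\tilde Q/\tilde\Pi$, where $Q$ is the symbol of $D_j$ or $D_iD_j$.

For $|\xi|\ge3\kappa$ we have $|\Pi|\gtrsim|\xi|^2$, so the two multipliers are $O(1/|\xi|)$ and $O(1)$. For $|\xi|\le3\kappa$, the symbol $Q_j$ of $D_j$ satisfies $\tilde Q_j\lesssim\min\{\kappa,\ell_j\tilde\Pi\}$. Together with $\tilde\Pi\gtrsim w^{-2}$, this gives all the bounds involving only $\|f\|_2$. Moreover $\tilde\Pi\gtrsim\kappa/w$ wherever $|Y_3|+1/w\ge c\kappa$. This proves the last assertion.

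Let $e$ be a unit vector parallel to $\zeta$. Since $|\Pi|\ge2|\zeta\cdot\xi|$, the same bounds give
$$
\tilde Q_j/\tilde\Pi\lesssim\big(|e\cdot\xi|+|\xi|/(\kappa\ell)\big)^{-1}.
$$
By the rescaled Sobolev inequality, this multiplier maps $L^{6/5}$ to $L^2$ with norm $O((\kappa\ell)^{2/3})$.

For the mixed-norm bound, only the region $|\xi|\le3\kappa$, $|Y_3|+1/w\le c\kappa$ remains. Fix $\xi_3$. The map $\xi'\mapsto\Pi\in\mathbb C$ is at most two-to-one. Its Jacobian $4|\zeta'\wedge\xi'|$ is comparable to $\kappa^2$ where $|\Pi|\le c\kappa^2$. Hence the area of $\{|\Pi|\le s\}$ in this region is $O(s^2/\kappa^2)$.

The multiplier there is $O(\kappa^2/(|\Pi|+\kappa/\ell))$, so its $L^3(d\xi')$ norm is $O(\kappa\ell^{1/3})$. The Hölder, Hausdorff–Young and Minkowski inequalities finish the proof. ∎

## 3 Proofs of Theorems 1.1 and 1.3 and Corollary 1.4

### 3.1 Configurations with $t$ fixed

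**Proposition 3.1.** *For every sufficiently large $t_0$ there is $\delta_0>0$ such that no configuration of type $(\delta_0,\delta_0)$ has $t=t_0$.*

*Proof.* Suppose that one exists. Here $o(1)$ denotes quantities tending to zero with $\delta_0$ for fixed $t_0$, uniformly in the configuration. We may decrease $k$ to $\max\{|\zeta|,t_0/w\}$, so that $\kappa/2\le k\le t_0\kappa$. By (C3),
$$
\operatorname{osc}_PA=\frac{o(1)}{\kappa w},\qquad\|W\|_{L^3(P)}=\frac{o(1)}{\kappa\ell^{2/3}w^{1/3}}=\frac{o(1)}{(\kappa\ell)^{2/3}} .\tag{3.1}
$$

**Step 1: new coordinates.** Multiply $A$ by $(A_{33}/\det A)^{1/2}$. This changes (2.1) only by constants, and gives $A=a+b\otimes b$ with $a=a_n$ and $b=e_3+o(1)$.

*Case 1: $|\zeta'|\ge\kappa/4$.* Rotate so that $\zeta'=(|\zeta'|,0)$. Let $X_1=(h-h(0))/|\zeta'|$. Let $X_2$ be the stream function with $X_2(0)=0$ whose gradient is $\bar a\nabla'X_1$ rotated through $\pi/2$. Then
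$$
DX'\,\bar a\,(DX')^T/\det DX'=\operatorname{diag}(1,\det\bar a).
$$
By Lemma 2.2(i), on $\frac34P$ the matrix $DX'$ is $I+o(1)$ and has oscillation $o(1)/(\kappa w)$. Moreover $|D^2X'|\lesssim o(1)/\ell+\varrho/\kappa+|\nabla\bar a|$.

*Case 2: $|\zeta'|<\kappa/4$.* Take $X'=a(0)^{-1/2}x'$. Replace $u$ by $e^{\psi-\zeta\cdot x}u$ and $\psi$ by $\zeta\cdot x$. By Lemma 2.2(i), this adds $o(1)/w$ to $V_0$.

In both cases, transform $u$ as a one-form and $A$ as a conductivity under $x\mapsto(X',x_3)$. Then apply the linear map that fixes $e_1,e_2$ and sends the transformed $b(0)$ to $e_3$. Call the final coordinates $X$.

Now $\psi$ is affine, with gradient $\zeta+o(\kappa)$, which we rename $\zeta$. Up to a constant factor,
$$
A=I+F+e_3\otimes g+g\otimes e_3+g\otimes g,\qquad|F|+|g|=o(1)/(\kappa w),\tag{3.2}
$$
where $F$ comes from $a$, and $e_3+g$ is the transformed $b$.

In Case 1, $|F|\lesssim|a-\bar a|$ because $\det a=1$. Both $\|a-\bar a\|_3/w$ and $\|\nabla(a-\bar a)\|_3$ are $O(\|W\|_3)$. The one-dimensional Sobolev inequality in $X_3$ and (3.1) therefore give
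$$
\|F\|_{L^3_{X'}L^\infty_{X_3}}\lesssim w^{2/3}\|W\|_3=o(1)/(\kappa\ell^{1/3}).\tag{3.3}
$$

Finally, $|\nabla g|$ and the new potential are bounded by $V_1+V_2$, where $\|V_1\|_3=o(1)(\kappa\ell)^{-2/3}$. The constant $V_2$ is $o(1)/\ell$ in Case 1 and $o(1)/w$ in Case 2.

**Step 2: a second-order equation.** In distributions,
$$
\nabla\cdot(gu_3)=\partial_3(g\cdot u)+O\big(|\nabla g||u|+|g||\nabla\times u|\big),
$$
as one sees by mollifying $g$. Hence (3.2) gives
$$
\nabla\cdot u=-\nabla\cdot\big(Fu+(g\cdot u)g\big)-2\partial_3(g\cdot u)+O\big((V_1+V_2)|u|\big).
$$
Insert this into $\Delta u=\nabla(\nabla\cdot u)-\nabla\times\nabla\times u$.

From now on plates refer to the $X$ coordinates. Take $\chi$ supported in $\frac12P$ and equal to one on $\frac14P$, with each derivative $\partial_j$ costing a factor $C/\ell_j$. Put $v=e^{\zeta\cdot X}u$. We apply Lemma 2.6 to $\chi v$, using
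$$
\Delta(\chi u)=\chi\Delta u+2\sum_j\partial_j\big((\partial_j\chi)u\big)-(\Delta\chi)u .
$$
The last two terms have size $O(\|v\|_{L^2(\frac12P\setminus\frac14P)})$. In $\chi\Delta u$ we move $\chi$ inside the derivatives. Every resulting term has size $o(1)\|v\|_{L^2(\frac12P)}$, for the following reasons.

- For $Fu$, use the mixed-norm size and (3.3) in Case 1, and the last assertion of Lemma 2.6 in Case 2.
- For $(g\cdot u)g$, use the size $(\kappa w)^2\|f\|_2$.
- For $\partial_3(g\cdot u)$, use the size $\kappa\ell_3\|f\|_2$.
- For $V_1$ and $V_2$, use the two sizes of $D_jf$.
- A derivative falling on $\chi$ is treated as a factor $D_0$.

Thus
$$
\|\chi v\|_2\le C\|v\|_{L^2(\frac12P\setminus\frac14P)}+o(1)\|v\|_{L^2(\frac12P)},
$$
with $C$ independent of $t_0$. Since $X'=x'+o(\ell)$ and $X_3=(1+o(1))x_3$, this contradicts (C1) when $t_0$ is large and $\delta_0$ is small. ∎

### 3.2 Configurations with $t$ large

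**Proposition 3.2.** *There are $\delta,\theta_0,\eta>0$ and $t_1\ge1$ such that no configuration of type $(\delta,\eta)$ has $\theta\le\theta_0$ and $t\ge t_1$.*

*Proof.* From such a configuration we construct either another one with $t$ at least halved, or one excluded by Proposition 3.1. This is enough, since $t$ cannot be halved indefinitely.

The parameters are fixed in Step 4, with $\eta$ chosen last. Now $o(1)$ refers to $\eta\to0$, uniformly in the configuration. Put
$$
K=t/\ell^2,\qquad M=t/w^2,\qquad N=(K^2M)^{1/3}.
$$
Then $k\langle W\rangle_P\le\eta N$, $\ \theta N\le K$ and $B=\delta\sqrt{KM}$.

**Step 1: an ellipsoid.** Take $\tilde\psi,\varrho$ from Lemma 2.2 and rescale $P$ to $Z$. Apply Lemma 2.4 with $t/2$ in place of $t$, with $m$ proportional to $e^{2\tilde\psi}|u|^2$, and with $\nu$ proportional to $\varrho^p+(\eta N)^p$.

In the original variables, let $L_1\ge L_2\ge L_3$ be the semi-axes of $\mathcal E$. Let $n_+$ be the direction of the shortest axis, with $n_+\cdot n\ge0$. Set
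$$
K_*=T/L_2^2,\qquad M_*=T/L_3^2,\qquad\Gamma=\Big(\frac{K_*^2M_*}{K^2M}\Big)^{1/2},\qquad\alpha=|n_+-n| .
$$
By Lemma 2.4(a),
$$
L_1\lesssim\sqrt s\,\ell,\qquad sw\lesssim L_3\lesssim\sqrt s\,w,\qquad\alpha L_2\lesssim\sqrt s\,w,\qquad L_1L_2L_3\asymp s^{3/2}\ell^2w/d .
$$
Consequently
$$
1\lesssim\frac{K_*}K,\frac{M_*}M\lesssim R^2,\qquad\alpha^2\lesssim\frac{K_*}M,\qquad\Gamma\asymp d\,\frac{L_1}{L_2}\ge d,\qquad\frac T{L_3}\lesssim k.\tag{3.4}
$$
Part (b) gives
$$
\int_{\mathcal E}\varrho^p\lesssim(\eta N)^p\,\Gamma^2L_2^2L_3.\tag{3.5}
$$

**Step 2: a new plate.** Let $\vartheta,\rho\in(0,1]$. Property (c) remains true when $\mathcal E$ is shrunk by the factor $\rho$ and $T$ is replaced by $\rho^2T$. Apply Lemma 2.5 to this smaller ellipsoid, with $\sigma=\min\{1,\vartheta L_2/L_3\}\ge\vartheta$.

We obtain a plate $P_+$ and a quadratic $q$. Marking the new quantities with a plus sign, we have
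$$
\theta_+\le\vartheta,\qquad t_+=c_1\sigma^2\rho^2T,\qquad M_+\asymp M_*,\qquad K_+\asymp\min\{K_*,\vartheta^2M_*\}.
$$
Write the tilt in the original variables as $\lambda\cdot x$, so that $|\lambda'|\le t/\ell$ and $|\lambda_3|\le t/w$. The function
$$
f=\tilde\psi+(\lambda\cdot x+q)/2
$$
satisfies (C1) on $P_+$ with exponent $2t_+$. By (3.4), $k_+=Ck$ bounds both $|\nabla f|$ and $t_+/w_+$.

Since $N_+\gtrsim\vartheta^{4/3}\Gamma^{2/3}N$, (3.5) gives
$$
k_+\langle W\rangle_{P_+}\lesssim\langle\varrho\rangle_{P_+}\lesssim\eta\,\vartheta^{-2}\rho^{-1}\,\Gamma^{2/p-2/3}N_+ .\tag{3.6}
$$
The exponent of $\Gamma$ is negative because $p>3$. This gain pays for all the constants lost in the construction.

**Step 3: a new weight.** In the frame of $P_+$, Lemma 2.2 gives
$$
|\nabla'^2\tilde\psi|\lesssim B+\Big(1+\frac{\alpha^2}\theta\Big)\varrho,\quad|\nabla'\partial_3\tilde\psi|\lesssim\alpha B+\Big(1+\frac\alpha\theta\Big)\varrho,\quad|\partial_3^2\tilde\psi|\lesssim\alpha B+\frac\varrho\theta .
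$$
The matrix $a_{n_+}-a_n$ is $O(\alpha)$, its gradient is $O(\alpha W)$, and its $(n,n)$ entry is $O(\alpha^2)$. Hence
$$
|\Delta_{n_+}\tilde\psi|\lesssim\alpha B+(\theta+\alpha+\alpha^2/\theta)\varrho .
$$
Since $q$ is harmonic on $n_+^\perp$, we also have
$$
|\Delta_{n_+}(\lambda\cdot x+q)|\lesssim(\theta+\alpha+\theta_+)kW+\eta K_+ .
$$

By (3.4), $\alpha/\theta\lesssim R$. The ratios $K_+/K$, $M_+/M$ and $\theta_+/\theta$ are bounded above and below in terms of $R$ and $\vartheta$. By (3.6), $\theta\langle\varrho\rangle_{P_+}=o(1)K$, provided that $\rho$ is bounded below independently of $\eta$.

Next, (3.4) gives
$$
\alpha B\lesssim\delta K_*,\qquad B\lesssim\delta\,\Gamma^{-1/2}\sqrt{K_*M_*}\le\delta\,\Gamma^{-1/2}M_* .
$$
Therefore, with $\mathsf e$ as in Lemma 2.3,
$$
\mathsf e/t_+\lesssim\alpha B/K_++o(1)\lesssim\delta\big(1+\vartheta^{-2}\Gamma^{-1/2}\big)+o(1),\tag{3.7}
$$
$$
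\theta_+\ell_+^2\langle\nabla'^2f\rangle_{P_+}/t_+\lesssim\vartheta+\delta\vartheta^{-1}\Gamma^{-1/2}+o(1).\tag{3.8}
$$
If (3.7) is small, Lemma 2.3 replaces $f$ by an adapted weight satisfying (C1) with exponent $t_+$. This gives a configuration. Its constant in (C2) is bounded by a multiple of the right-hand side of (3.8). The first condition in (C3) is governed by (3.6), and the other two are inherited.

**Step 4: the parameters.** Take $t_0,\delta_0$ from Proposition 3.1, with $t_0$ large enough for Lemma 2.5. Choose successively
$$
\vartheta_1\ll\delta_0,\qquad\delta\ll\vartheta_1^2,\qquad\theta_0\ll\delta,
$$
and then $R$ so large that $\theta_0^{-2}(R^{-1/2}+R^{2/p-2/3})\ll1$. Set $T_0=t_0/(c_1\vartheta_1^2)$, and let $t_1=CRT_0$ be large enough for Step 1.

Suppose first that $c_1\theta_0^2T\ge t_1$. Then $T\ge RT_0$, so $\Gamma\gtrsim d\asymp R$. Take $\vartheta=\theta_0$ and $\rho=1$. For small $\eta$, (3.6)–(3.8) give a configuration of type $(\delta,\eta)$ with $\theta_+\le\theta_0$ and $t_1\le t_+\le t/2$.

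Otherwise take $\vartheta=\vartheta_1$, and choose $\rho$ so that $t_+=t_0$. Then $t_0\theta_0^2/t_1\le\rho^2\le1$. Since $\Gamma\gtrsim1$, for small $\eta$ we obtain a configuration of type $(\delta_0,\delta_0)$. This contradicts Proposition 3.1. ∎

### 3.3 Proof of Theorem 1.3

Suppose that $u\ne0$. Then some ball on which $u=0$ touches $\operatorname{supp}u$ at a point of $\Omega$, which we take as the origin. After a linear change of variables, $A(0)=I$ and $u=0$ on $B(re_1,r)$ for all small $r$.

Dilate by $1/r$ and invert in the sphere $\partial B(e_1,1)$. Near the origin, the support of the transformed one-form lies in $\{x_1\ge|x|^2/2\}$ and contains $0$.

The inversion is conformal. It therefore conjugates $A$ by a smooth orthogonal matrix field and multiplies it by a smooth positive scalar. After dividing by this scalar, we have (2.1) on a fixed ball, with $V_0$ independent of $r$. Since $p>3$,
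$$
\|A-I\|_\infty+\|W\|_p\to0\qquad\text{as }r\to0 .
$$

Fix a small plate centred at $0$, with normal $e_3$, $\theta=\theta_0$ and $V_0\ell\le\eta$. Let $h_1$ be the $\bar a$-harmonic function with boundary values $-x_1$. Then $h_1\to-x_1$ uniformly as $r\to0$. Put $\psi=kh_1$ and $t=kw^2/100$.

For small $r$, (C2) and (C3) hold for every $k$. On $\operatorname{supp}u\setminus\frac18P$ we have $x_1\ge w^2/128$, whereas every neighbourhood of $0$ carries positive mass. So, with $r$ small and fixed, (C1) holds for all large $k$. This contradicts Proposition 3.2. ∎

### 3.4 Proofs of Theorem 1.1 and Corollary 1.4

*Proof of Theorem 1.1.* Let $u=(E,H)$ be a compactly supported solution with $J=K=0$. Write $\mu=\sigma\epsilon$, where $\sigma=\operatorname{tr}\mu/\operatorname{tr}\epsilon$. On each $\Omega_j$,
$$
\nabla\cdot(\epsilon E)=0,\qquad\nabla\cdot(\epsilon H)=-\sigma^{-1}\nabla\sigma\cdot\epsilon H .
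$$
So Theorem 1.3 applies there with $A=\epsilon$. Hence $S=\operatorname{supp}u$ is a union of some of the sets $\overline{\Omega_j}$.

Suppose that $S\ne\emptyset$. We argue as in [4]. Finitely many closed sets $\partial\Omega_j$ with $\Omega_j\subset S$ cover $\partial S$. So there are a point of $\partial S$, a connected neighbourhood $O$ of it, and such an index $j$ with $\partial S\cap O\subset\partial\Omega_j$.

Since $\Omega_j$ is Lipschitz, we may assume that $O\setminus\overline{\Omega_j}$ is connected. This set misses $\partial S$ and contains points outside $S$, so $u$ vanishes on it. Shrink $O$ so that the $W^{1,p}$ extensions of $\epsilon|_{\Omega_j}$ and $\sigma|_{\Omega_j}$ are positive there. Then $u$ solves the Maxwell equations in $O$ with these extended coefficients. Theorem 1.3 gives $u=0$ in $O$, a contradiction.

This proves uniqueness, and existence follows as in §1.1. ∎

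*Proof of Corollary 1.4.* The assertion is local. On a ball, $L^{p/2}\subset W^{-1,p}$. When a small ball is rescaled to unit size, the norms of $b$ and $q$ become small. A Neumann series therefore gives a solution $h\in1+W_0^{1,p}$ of the equation with $|h-1|\le\frac12$. The field $u=\nabla(v/h)$ is curl-free and satisfies
$$
\nabla\cdot(Au)=-(b+2A\nabla h/h)\cdot u .
$$
Theorem 1.3 applies to it. ∎

## 4 Proof of Theorem 1.2

By scaling we take $\epsilon_0=\mu_0=1$. It suffices to find $\epsilon$ and a real field $E\ne0$ of class $C^2$, supported in the closed unit ball, with $\nabla\times\nabla\times E=\omega^2\epsilon E$. We first construct a medium $\epsilon^0$ and an approximate null field of
$$
L=\nabla\times\nabla\times{}-\omega^2\epsilon^0 .
$$

### 4.1 The medium and the decay profile

We use spherical coordinates $(r,\vartheta,\phi)$ and write matrices in the frame $(e_r,e_\vartheta,e_\phi)$. The constants $C_0,C_1,C_2,j_0$ will be chosen large, in that order. For $j\ge4$ put $D_j=\pi2^{-(j+j_0)^2}$, and choose the following smooth functions.

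- $\chi_j(r)\ge0$ is a dyadic cut-off supported in $2^{-j-1}\le1-r\le2^{-j+1}$, with $\sum\chi_j=1$ for $15/16\le r<1$.
- $G_j$ is even and $1$-periodic, with $G_j''=1$ outside the $D_j$-neighbourhood of $\frac12+\mathbb Z$. It satisfies $G_j=O(1)$ and $G_j^{(m)}=O(D_j^{1-m})$ for $m\ge1$.
- $b_j(r,\vartheta)\in[0,1]$ is a product of rescaled cut-offs, equal to one on the *ridge*
$$
\mathcal R_j=\{r\in\operatorname{supp}\chi_j,\ \operatorname{dist}(\vartheta/D_j,\tfrac12+\mathbb Z)\le D_j\}.
$$
It is supported where this distance is at most $2D_j$ and $2^{-j-2}<1-r<2^{-j+2}$.
- $s_1,s_2$ are $1$-periodic with mean zero, and $\max\{s_1,s_2\}\ge1$ everywhere. The periodic functions $S_1,S_2$ satisfy $S_1''=s_1$ and $S_2'=8(s_1-s_2)$.
- $F$ satisfies $F'>0$ on $[\frac12,1)$, $F''=-C_0F'$ on $[\frac12,0.96]$, and $F(r)=\exp(1/(1-r))$ near $1$.
- $\beta(r)\in[0,1]$ is zero for $r\le0.72$ and one for $r\ge0.75$.

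The supports of the $b_j$ are disjoint. Indeed, if $i<j\le i+3$, the central angles of $\mathcal R_i$ are multiples of $D_j$, and $D_i^2\ll D_j$.

On $\frac12\le r<1$ define
$$
\sigma=r-\sum_jC_14^j\chi_jD_j^2\,G_j(\vartheta/D_j)-\sum_jC_24^jb_jD_j^6\,S_1(r/D_j^3),\tag{4.1}
$$
$$
\epsilon^0=\operatorname{diag}\Big(4+\sum_jC_24^jb_jD_j^3\,S_2(r/D_j^3),\ \ 1,\ \ 1+\beta\sin^2\vartheta\Big).\tag{4.2}
$$
Both are smooth, including on the axis.

The gradient of the $j$th term in (4.2) is $O(C_24^j)$, and it is supported on a set of volume $O(D_j)$. Thus $\nabla\epsilon^0\in L^p$ for every finite $p$. As $r\to1$, $\epsilon^0$ tends uniformly to $\operatorname{diag}(4,1,1+\sin^2\vartheta)$. Extend this limit smoothly and positively to $r\ge1$, with $\epsilon^0=I$ for $r\ge2$.

For a large parameter $\Lambda$, put
$$
\varphi=-\Lambda F(\sigma),\qquad\tau=\Lambda F'(\sigma).
$$
Our field will have size roughly $e^\varphi$ and local frequency $\tau$.

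At a given point let $j=\max\{4,\lfloor-\log_2(1-r)\rfloor\}$ and $D=D_j$. Only indices $i$ with $|i-j|\le2$ contribute there. For large $j_0$ they satisfy $D^{1.01}\le D_i\le D^{0.99}$, and $C_216^j\le D^{-0.01}$. In particular $\nabla\sigma=e_r+O(D^{0.9})$. For any fixed $C$, once $\Lambda$ is large,
$$
D^{-C}\le\tau^{1/10}\quad\text{throughout }\tfrac12\le r<1.\tag{4.3}
$$

For $A\in\{I,\epsilon^0\}$, let $\zeta(\alpha)=-\nabla\sigma+i\xi(\alpha)$. Here $\xi(\alpha)$ is the component of $\cos\alpha\,e_\phi+\sin\alpha\,e_\vartheta$ that is $A$-orthogonal to $\nabla\sigma$, rescaled so that $A\zeta\cdot\zeta=0$. If $A'$ is the other of the two matrices, then (4.2) gives $|A'\zeta\cdot\zeta|\ge\frac12$. With $Z=A\zeta$, define
$$
\mathcal B=\tau^{-1}\nabla^2\varphi\,Z\cdot\bar Z+\tfrac12\operatorname{Re}\sum_m\bar Z_m\,(\partial_mA)\zeta\cdot\zeta .
$$

**Lemma 4.1 (One of the two polarisations is always available).** *At each point of the shell off the axis, there are $A\in\{I,\epsilon^0\}$ and $\alpha_0\in\{0,\pi/2\}$ such that $\mathcal B\ge1$ for $|\alpha-\alpha_0|\le D^{0.9}$. The choice $A=I$ is made only on the supports of the $b_i$.*

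*Proof.* Choose $A=I$ if the point lies in some $\operatorname{supp}b_i$ and $s_1(r/D_i^3)\ge1$. Otherwise choose $A=\epsilon^0$. We have
$$
\tau^{-1}\nabla^2\varphi=-\nabla^2\sigma-(F''/F')\,\nabla\sigma\otimes\nabla\sigma .
$$
Up to $O(D^{1/2})$, $\mathcal B$ is the sum of three contributions.

The first comes from $F$, the term $r$ in (4.1), and the part of $A$ not involving the $b_i$. It is at least $2$ for $r\le0.95$ if $C_0$ is large. It is at least $-C4^j$ everywhere, with $C$ depending on $F$.

The second comes from the terms containing $b_i$. If $A=I$, it equals $C_24^ib_is_1$. If $A=\epsilon^0$, then $\zeta_r\approx-1$ and $Z_r\approx-4$, and it equals
$$
C_24^ib_i\big(16s_1-16(s_1-s_2)\big)=16\,C_24^ib_is_2 .
$$
By our choice of $A$, it is at least $C_24^ib_i$ in both cases.

The third comes from the first sum in (4.1). The Hessian of this sum has $\vartheta\vartheta$ entry $r^{-2}\sum C_14^i\chi_iG_i''+O(D^{0.9})$ and $\phi\phi$ entry $O(C_14^j)$. Its other entries are $O(D^{0.9})$.

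Off the ridges, take $\alpha_0=\pi/2$. Then $Z_\phi=O(D^{0.9})$, and the third contribution is at least $cC_14^j\sum\chi_i$. This suffices if $C_1$ is large.

On a ridge, take $\alpha_0=0$. Then $Z_\vartheta=O(D^{0.9})$, while the $\vartheta\vartheta$ entry is $O(D^{-1.1})$. So the third contribution is $O(C_14^j)$. Here $b_i=1$, and the second contribution dominates if $C_2$ is large. ∎

A single function of mean zero cannot be positive everywhere. This is why two polarisations are needed.

### 4.2 Wave packets

**Lemma 4.2 (Local approximate solutions).** *Fix $N$, and let $\Lambda$ be large. For each $z$ off the axis with $0.55\le|z|<1$, there are four real smooth fields $E_{z,l}$ supported in $B(z,\tau^{-1/3})$, where $\tau=\tau(z)$, such that*
$$
|\partial^\gamma E_{z,l}|\le\tau^{|\gamma|+1}e^\varphi,\qquad|\partial^\gamma LE_{z,l}|\le\tau^{-N}e^\varphi\qquad(|\gamma|\le5).
$$
*Three of the vectors $e^{-\varphi(z)}E_{z,l}(z)$ have determinant at least $\tau^{-1/4}$ in absolute value.*

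*Proof.* Take $A,\alpha_0$ from Lemma 4.1, and let $\alpha\in\{\alpha_0,\alpha_0+D^{0.9}\}$.

**The phase.** We find a formal power series $\Phi$ at $z$ with
$$
\Phi(z)=0,\qquad\nabla\Phi(z)=\zeta,\qquad A\nabla\Phi\cdot\nabla\Phi=0 .
$$
Its Hessian $H_1+iH_2$ must satisfy $(H_1+iH_2)Z=-g/2$, where $g_m=(\partial_mA)\zeta\cdot\zeta$. Take $H_1=\tau^{-1}\nabla^2\varphi(z)-\mathcal B|Z|^{-2}I$.

The remaining equation is $H_2Z=y$, where $y=i(g/2+H_1Z)$. By the definition of $\mathcal B$, the number $\bar Z\cdot y$ is real. Since $\operatorname{Re}Z$ and $\operatorname{Im}Z$ are independent, a real symmetric solution $H_2$ exists. Each higher homogeneous part $\Phi_m$ is found by prescribing $Z\cdot\nabla\Phi_m$, which is always possible.

**The amplitude.** Work with formal series in $x-z$ and $1/\tau$, and let $\nabla_\tau=\nabla+\tau\nabla\Phi$. Three equations can be solved order by order.

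- The equation $\nabla_\tau\cdot A'\nabla_\tau a=f$ is solvable with a gain $\tau^{-2}$, since $A'\zeta\cdot\zeta\ne0$.
- The equation $\nabla_\tau\cdot A\nabla_\tau a=f$ is solvable with a gain $\tau^{-1}$, since its leading part is a transport operator in the direction $Z\ne0$.
- If $\nabla_\tau\cdot G=0$, then $\nabla_\tau\times X=G$ is solvable with a gain $\tau^{-1}$, since a vector annihilated by $\nabla\Phi$ is a cross product with $\nabla\Phi$.

For such $G$, we can therefore solve $\nabla_\tau\times X=G$, $\nabla_\tau\cdot(BX)=0$ by adding a gradient. There is no loss if $B=A$, and a gain $\tau^{-1}$ if $B=A'$.

Start from $X_0=\tau^{-1}\nabla_\tau a$, where $\nabla_\tau\cdot A\nabla_\tau a=0$ and $a(z)=1$. Let $B_m$ be $A$ for even $m$ and $A'$ for odd $m$, and solve
$$
\nabla_\tau\times X_{m+1}=\omega B_mX_m,\qquad\nabla_\tau\cdot(B_{m+1}X_{m+1})=0 .
$$
Then $X_m=O(\tau^{-\lceil m/2\rceil})$. The sum of those $X_m$ with $B_m=\epsilon^0$, multiplied by $e^{\tau\Phi}$, is a formal null field of $L$.

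If $A=\epsilon^0$, its leading value at $z$ is $v(\alpha)=\zeta$. If $A=I$, the leading coefficient $v$ of $X_1$ solves $\zeta\times v=\omega\zeta$ and $\epsilon^0\zeta\cdot v=0$. After normalisation, the leading value is then $v(\alpha)=\zeta\times\epsilon^0\zeta$.

**Truncation.** Truncate all series at an order depending on $N$. Their coefficients are bounded by a power of $1/D$, and so are the derivatives of $\epsilon^0$ and $\varphi/\tau(z)$ near $z$. By (4.3) and $\mathcal B\ge1$,
$$
\varphi(z)+\tau\operatorname{Re}\Phi(x)\le\varphi(x)-c\tau|x-z|^2\qquad(|x-z|\le\tau^{-1/3}).
$$
Multiply the truncated field by $e^{\varphi(z)}$ and by a cut-off at scale $\tau^{-1/3}$. Relative to $e^\varphi$, the truncation error is an arbitrarily high power of $1/\tau$, and the cut-off error is $O(e^{-c\tau^{1/3}})$. Real and imaginary parts, for the two values of $\alpha$, give the four fields.

**The determinant.** If $A=\epsilon^0$, use $\nabla\sigma$ and the two vectors $\xi(\alpha)$.

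If $A=I$, then $v(\alpha)$ is a diagonal matrix, with entries of size at least $c\sin^2\vartheta\ge D^3$, applied to $(\zeta_\vartheta\zeta_\phi,\zeta_\phi\zeta_r,\zeta_r\zeta_\vartheta)$. As a function of $\alpha$, this vector is $C^2$-close to $-(\sin\alpha\cos\alpha,\ i\cos\alpha,\ i\sin\alpha)$. At $\alpha_0$, the imaginary part of this model curve and the real and imaginary parts of its derivative are orthonormal.

In both cases some determinant is bounded below by a fixed power of $D$. The claim follows from (4.3). ∎

### 4.3 The core

In $r\le0.72$ we take $\epsilon^0=\operatorname{diag}(\epsilon_r(r),\epsilon_t(r),\epsilon_t(r))$. For $r\ge\frac12$, (4.2) gives $\epsilon_r=4$ and $\epsilon_t=1$. Let $Y$ be a spherical harmonic of degree $n$. The field
$$
\frac{n(n+1)R}{\epsilon_rr^2}\,Ye_r+\frac{R'}{\epsilon_tr}\,\nabla_{S^2}Y\tag{4.4}
$$
is annihilated by $L$ whenever
$$
(R'/\epsilon_t)'+\big(\omega^2-n(n+1)/(\epsilon_rr^2)\big)R=0 .
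$$
For $r\ge\frac12$, one solution is $\sqrt r\,\mathsf Y_\nu(\omega r)$, where $\mathsf Y_\nu$ is the Bessel function of the second kind and $4\nu^2=n^2+n+1$. Choose $n\asymp\Lambda$ with $\nu\ge2\Lambda\max_{[1/2,3/4]}F'$.

Extend $\epsilon_r,\epsilon_t$ smoothly and positively inwards, both equal to one near the origin. Multiply them by $1+\lambda\chi(r)$, where $\chi\ge0$ is supported in $r<\frac12$ and equals one near $0$.

The Prüfer angle at $r=\frac12$ of the regular solution is continuous in $\lambda$. It tends to infinity with $\lambda$, because the number of zeros does. We can therefore fix $\lambda\ge0$ so that the regular solution is a multiple of $\sqrt r\,\mathsf Y_\nu(\omega r)$ for $r\ge\frac12$. This completes the definition of $\epsilon^0$.

Put $\varphi_0=-\Lambda F(0.6)-\nu\log(r/0.6)$. As $\nu\to\infty$, $\mathsf Y_\nu(s)\sim-\pi^{-1}\Gamma(\nu)(2/s)^\nu$ locally uniformly, and this may be differentiated. So we can normalise $R$ to have $R\asymp e^{\varphi_0}$ and $-R'\asymp\nu e^{\varphi_0}$ on $[\frac12,0.72]$.

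On this interval, $\varphi_0\ge\varphi$ exactly when $r\le0.6$, and $\varphi_0\le\varphi-c\Lambda$ for $r\ge0.68$. Let $\varphi^+$ equal $\varphi_0$ for $r\le0.6$ and $\varphi$ for $r\ge0.6$.

Let $Y$ run through a real orthonormal basis of degree $n$, and cut the fields (4.4) off in $0.68\le r\le0.7$. The resulting errors are $O(e^{-c\Lambda}e^{\varphi^+})$. By the addition theorem, the sum of the tensor squares of these fields is at least $ce^{2\varphi_0}I$ on $\frac12\le r\le0.6$. By the Cauchy–Binet formula, at each such point three of them have determinant at least $\tau^{-C}e^{3\varphi_0}$ in absolute value.

### 4.4 Assembling an exact solution

Below, the exponents $C$ do not depend on $N$ or on the integer $m$, and $\Lambda$ is chosen last.

Take the packets of Lemma 4.2 on a net of centres with local spacing $\tau^{-3}$, together with the cut-off core fields. Let $E^0$ be their locally finite sum, with independent coefficients uniformly distributed in $[-1,1]$. Then $LE^0=0$ for $r\le0.54$. On $0.52\le r<1$,
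$$
|\partial^\gamma E^0|\le\tau^Ce^{\varphi^+},\qquad|\partial^\gamma LE^0|\le\tau^{C-N}e^{\varphi^+}\qquad(|\gamma|\le5).
$$
Conditioning on all but three coefficients and using the determinant bounds, we get
$$
\mathbb P\big(|E^0(x)|\le se^{\varphi^+(x)}\big)\le\tau(x)^Cs^3\qquad(s>0).\tag{4.5}
$$

To absorb the error into $\epsilon^0$, we must first remove it near the zeros of $E^0$. Cover $0.53\le r<1$ by balls $B(y,h_y)$, with $h_y=\tau(y)^{-m}$, whose fourfold dilates have bounded overlap. Call $y$ *bad* if $|E^0|\le h_ye^{\varphi^+}$ somewhere in its ball.

By the gradient bound and (4.5), $y$ is bad with probability at most $\tau(y)^Ch_y^3$. Hence
$$
\mathbb E\sum_{y\ \rm bad}\tau(y)^{-C-1}\lesssim\int\tau^{-1}\,dx<1 .
$$
Fix coefficients for which this sum is at most one. A ball of radius $1/\tau$ then contains $O(\tau^{C+1})$ bad centres. Taking $m\ge C+4$, each component of $\bigcup_{\rm bad}B(y,4h_y)$ has diameter at most $\tau^{-2}$.

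For each component, solve $LV=LE^0$ on a ball of radius $1/\tau$ centred in it, with perfectly conducting boundary conditions. The non-zero Maxwell eigenvalues of that ball are at least $c\tau^2\gg\omega^2$. So the solution exists and $\|V\|_2\le C_\omega\|LE^0\|_2$. We have $\nabla\cdot(\epsilon^0V)=-\omega^{-2}\nabla\cdot LE^0$. Interior div–curl regularity and the embedding $H^5\subset C^3$ then give, on the component,
$$
|\partial^\gamma V|\le\tau^{C-N}e^{\varphi^+}\qquad(|\gamma|\le3).
$$
Multiply $V$ by a cut-off that equals one on the balls $B(y,2h_y)$ of its component and is supported in the balls $B(y,3h_y)$. Subtract all these corrections from $E^0$, and call the result $E$.

The error $Q=\omega^{-2}LE$ vanishes for $r\le0.535$ and on every bad ball $B(y,2h_y)$. If $N$ is large, then on its support
$$
|E|\ge c\tau^{-m}e^{\varphi^+},\qquad|Q|+|\nabla Q|\le\tau^{C+3m-N}e^{\varphi^+}.
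$$
Define $\epsilon=\epsilon^0$ off the support of $Q$, and on that support put
$$
\epsilon=\epsilon^0+\frac{Q\otimes E+E\otimes Q}{|E|^2}-\frac{(Q\cdot E)\,E\otimes E}{|E|^4}.
$$
Then $\epsilon$ is real and symmetric, it is smooth in the unit ball, and $(\epsilon-\epsilon^0)E=Q$.

For large $N$, both $\epsilon-\epsilon^0$ and its gradient are at most $1/\tau$. This quantity is uniformly small and tends to zero as $r\to1$. Hence $\epsilon$ is continuous and uniformly positive, and $\epsilon-I\in W^{1,p}(\mathbb R^3)$ for every finite $p$.

Finally, $\tau^Ce^\varphi\to0$ as $r\to1$ for every $C$. So $E$, extended by zero, is a $C^2$ solution of $\nabla\times\nabla\times E=\omega^2\epsilon E$ in $\mathbb R^3$. It is non-zero because not every centre is bad. Taking $H=(i\omega)^{-1}\nabla\times E$ completes the proof. ∎
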